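\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cm}{\mathscr C}
\newcommand{\V}{\mathscr V}
\renewcommand{\Re}{\operatorname{Re}}

\title{Positivity and uniform bounds along the global curves\\
of rotating vortex patches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hassainia, Masmoudi and Wheeler constructed global curves of $m$-fold
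symmetric rotating vortex patches issuing from the disk. For every
$m\ge3$ we prove that the Laurent coefficients of the Schwarz function
and of the exterior conformal map are positive along the whole curve.
We deduce that the angular velocity satisfies
$\frac12-\frac3{4m}<\Omega<\frac12-\frac1{2m}$, where the upper bound
is Kelvin's frequency and is sharp. In fact the curve is trapped
between two explicit parabolas. We also bound the shape of the patches
explicitly, and show that the outermost singularities of the exterior
flow are $m$ square-root branch points which approach the crests. The
proof turns the free boundary problem into a fixed-point equation for
a probability distribution on the integers.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}

Let $D\subset\C$ be a bounded simply connected domain, and let
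\[
  \psi(z)=\frac1{2\pi}\int_D\log|z-\zeta|\,dA(\zeta)
\]
be its stream function. The vorticity $1_D$ rotates rigidly under the
two-dimensional Euler equations, with angular velocity $\Omega$, when
\begin{equation}\label{eq:patch}
  \Psi:=\psi-\tfrac12\Omega|z|^2-e_0=0\quad\text{on }\partial D
\end{equation}
for some constant $e_0$. We write $\D$ for the unit disk, $\T$ for its
boundary, and $\Omega_m=(m-1)/2m$. Our starting point is the following
result.

\begin{theorem}[Hassainia--Masmoudi--Wheeler
{\cite[Theorem 1.1 and Sections 4--6]{HMW}}]\label{thm:HMW}
For each $m\ge2$ there is a curve $\cm$ of solutions of
\eqref{eq:patch}, parametrized by $s\in[0,\infty)$, whose exterior
conformal maps
\[
  \phi(w)=w+\sum_{n\ge1}a_nw^{1-nm},\qquad a_n\in\R,
\]
and angular velocities depend continuously on $s$ in
$C^{3+\alpha}(\T)\times\R$. At $s=0$ we have $D=\D$ and
$\Omega=\Omega_m$. For $s>0$ the boundary is an analytic polar graph
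$r=R(\theta)$, with $R$ even, $2\pi/m$-periodic and strictly
decreasing on $[0,\pi/m]$. Moreover $0<\Omega<\frac12$, $\Psi_r>0$ on
$\partial D$, and $\min_{\partial D}\Psi_r\to0$ as $s\to\infty$.
\end{theorem}

This theorem does not say where in $(0,\frac12)$ the angular velocity
lies, or how far the patches are from a disk. We answer both questions
with explicit constants, by showing that a positivity property
persists along $\cm$.

From now on each patch is dilated so that $R(0)=1$. Its \emph{crests}
are then the $m$th roots of unity, and $D\subset\D$. The dilation does
not change $\Omega$, and we keep the notation $\phi$, $a_n$ for the
undilated map. We measure amplitude by
\[
  \beta=1-\frac{2\Psi_r(1)}{1-2\Omega},
\]
so that $\beta=0$ for the disk and $\beta=1$ would mean stagnation at
the crests. The \emph{harmonic moments} of $D$ are
\begin{equation}\label{eq:moments}
  p_n=\frac1{2\pi i}\int_{\partial D}\bar z\,z^{-nm}\,dz,
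  \qquad n\in\Z.
\end{equation}
We will see that $\sum_n p_nz^{nm-1}$ converges near $\T$, and that
near the crests it is the Schwarz function of $\partial D$, that is,
the holomorphic extension of $\bar z$ from the boundary.

\begin{theorem}\label{thm:main}
Let $m\ge3$. Every patch on $\cm$ with $s>0$ has the following
properties.
\begin{enumerate}[label=\rm(\alph*)]
\item\label{it:pos} {\rm(Positivity)} We have $a_n>0$ for all $n\ge1$
  and $p_n>0$ for all $n\in\Z$. Moreover $\sum_np_n=1$.
\item\label{it:omega} {\rm(Angular velocity)} We have $0<\beta<1$ and
  \begin{equation}\label{eq:parabolas}
    \Omega_m-\frac{\beta^2}{4m}<\Omega<\Omega_m-\frac{\beta^2}{256m}.
  \end{equation}
  In particular $\frac12-\frac3{4m}<\Omega<\frac12-\frac1{2m}$.
\item\label{it:shape} {\rm(Shape and interior flow)} We have
  $\min R>8^{-1/m}\max R$. The function $\Psi_r/r$ is positive on
  $\overline D\setminus\{0\}$ and is smallest exactly at the crests.
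  As $s\to\infty$, $\beta\to1$.
\item\label{it:sing} {\rm(Singularities)} There is $z_*\in(\beta,1)$
  such that $\partial_z\psi$ continues analytically from
  $\C\setminus\overline D$ to $\{|z|>z_*\}$. Its only singularities on
  $|z|=z_*$ are square-root branch points at $z_*e^{2\pi ik/m}$. For
  some $C>0$,
  \[
    \int_Dz^{nm}\,dA\sim Cn^{-3/2}z_*^{nm}\quad\text{as }n\to\infty.
  \]
\end{enumerate}
\end{theorem}

The bound $\Omega<\Omega_m$ is sharp, because $\Omega\to\Omega_m$ as
$s\to0$. In that limit we also show that
$(\Omega_m-\Omega)/\beta^2\to(m-1)/4m^2$. Hence the number $4$ in
\eqref{eq:parabolas} cannot be replaced by a larger one independent of
$m$. The number $256$ is not optimized. The restriction $m\ge3$ is
necessary: for $m=2$ the curve consists of Kirchhoff's ellipses, for
which $a_2=0$, $\Omega\to0$ and $\min R/\max R\to0$.

\begin{corollary}[Attained angular velocities]\label{cor:range}
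For $m\ge3$, every $\Omega\in(\Omega_m-\frac1{256m},\Omega_m)$ occurs
on $\cm$. Consequently every $\Omega\in(\frac{127}{256},\frac12)$ is
the angular velocity of a noncircular simply connected patch with
analytic boundary. Up to similarity there are at least
$\frac1{128(1-2\Omega)}-1$ such patches.
\end{corollary}

Theorem~\ref{thm:main} confines the curve but does not classify the
solutions on it. We have not been able to prove the following
statement, and we do not know whether $\beta$ is monotone along $\cm$.

\begin{conjecture}[Uniqueness]
For $m\ge3$ and $\beta\in(0,1)$, there is exactly one patch on $\cm$
with amplitude $\beta$.
\end{conjecture}

\subsection{Historical discussion}

Rotating patches with $m\ge3$ were first computed by Deem and
Zabusky~\cite{DZ}. The local curves are due to Burbea~\cite{Burbea};
see \cite{HMV1,CCG} for complete proofs and boundary regularity. Wu,
Overman and Zabusky~\cite{WOZ} followed the curves numerically to
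patches with right-angled corners. In these computations, and in those
of \cite[Section 7]{HMW}, $\Omega$ stays below $\Omega_m$. We know of
no earlier proof of this away from the disk.

The bounds $0<\Omega<\frac12$ hold for every nonradial
patch~\cite{Fraenkel,Hmidi,GPSY}. The closest earlier result to parts
\ref{it:omega} and \ref{it:shape} is due to Park~\cite{Park}. He
proved that $\frac12-\Omega\le C/m$, and that the patches on $\cm$ lie
within $C/m$ of a disk, when $m\ge m_0$. His constants $C$ and $m_0$
are not specified, but his first bound holds for all noncircular
simply connected $m$-fold patches with $C^2$ boundary, whereas ours
concerns $\cm$. More recently, Huang, Tong and Zheng~\cite{HTZ}
constructed patches with right-angled corners for $m\ge12$ by a
separate fixed-point argument. These satisfy
$\frac12-\frac4m\le\Omega\le\frac12-\frac\kappa m$ for some
$\kappa>0$, and $\min R\ge e^{-4/m}\max R$. Singular points of
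Lipschitz patches are classified in~\cite{WZZ}. We do not study
corners here.

Parts \ref{it:pos} and \ref{it:sing} have counterparts for Stokes
waves, which suggested them. Plotnikov and Toland~\cite{PT} proved
that the Fourier coefficients of the slope angle are positive and
log-convex, and Grant~\cite{Grant} identified the singularity above
the crest as a square root. The Schwarz function~\cite{Davis} and its
splitting into two Cauchy integrals have been used for rotating
patches before, for instance in~\cite{HMV2}. Expansions of interior
harmonic moments in terms of exterior ones, with nonnegative
combinatorial coefficients, appear in work on the dispersionless Toda
hierarchy~\cite{NZ}. Proposition~\ref{prop:moments} below is in that
spirit, although we use no result from that theory.

\subsection{Outline of the proof}

Inside a rotating patch, $\Psi$ is a multiple of the torsion function
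of $D$, the solution of $\Delta\tau=4$ which vanishes on $\partial D$.
In Section~\ref{sec:form} we describe domains by the Taylor
coefficients $u_k$ of the harmonic part of $\tau$. When these are
nonnegative, the moments $p_n$ are the law of an integer-valued random
variable, determined by a recursion of branching type. The patch
rotates when $p_n=(1-2\Omega)u_n$ for all $n\ge1$.

In Section~\ref{sec:pos} we show that positivity persists along $\cm$.
The difficulty is that infinitely many strict inequalities do not form
an open condition. We therefore drop the first $N$ equations and solve
the others inside the cone of nonnegative sequences. A dimension count
then shows that the resulting family contains every nearby rotating
patch.

In Section~\ref{sec:bounds} we obtain the bounds on $\Omega$ and $R$
from elementary estimates of probabilities. In Section~\ref{sec:sing}
we locate the singularities, treat the conformal map, and finish the
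proofs.

We often use Pringsheim's theorem~\cite[Theorem IV.6]{FS}: a power
series with nonnegative coefficients and radius of convergence
$\varrho\in(0,\infty)$ is singular at the point $\varrho$.

\section{Formulation and preliminaries}\label{sec:form}

Throughout, $m\ge3$ is fixed and
\[
  c=m(1-2\Omega),\qquad\text{so that}\qquad
  \Omega_m-\Omega=\frac{c-1}{2m}.
\]

\subsection{Polar graphs and their moments}

Let $E$ be the Banach space of continuous, even, $2\pi/m$-periodic
real functions with the supremum norm. For positive $R\in E$ let
$D_R=\{r<R(\theta)\}$, let $\psi_R$ be its stream function, and put
\begin{equation}\label{eq:pR}
  p_n(R)=\frac1{\pi(2-nm)}\int_0^{2\pi}R^{2-nm}\cos nm\theta\,d\theta,
  \qquad n\in\Z.
\end{equation}
Each $p_n$ is a smooth function of $R$. If $R\in C^1$, integration by
parts shows that \eqref{eq:pR} agrees with \eqref{eq:moments}. The
number $\pi p_n$ is the integral of $z^{-nm}$ over $D_R$, where a small
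disk about $0$ is removed if $n\ge1$. Expanding the logarithmic kernel
therefore gives
\begin{alignat}{2}
  4\psi_R&=|z|^2-\frac2m\sum_{n\ge1}\frac{p_n}n\Re z^{nm}+\text{const}
  &\qquad&\text{for }|z|<\min R,\label{eq:inner}\\
  4\partial_z\psi_R&=\sum_{n\ge0}p_{-n}z^{-nm-1}
  &&\text{for }|z|>\max R.\label{eq:outer}
\end{alignat}
We recall two standard facts. The gradients $\nabla\psi_R$ have a
common modulus of continuity for bounded sets of $R$, and they depend
continuously on $R$ in the supremum norm. Thus $R$, $c$, $e_0$,
$\beta$ and each $p_n$ are continuous along $\cm$. For $s>0$ the
function $R^{2-m}$ is strictly increasing on $[0,\pi/m]$, so
\eqref{eq:pR} gives
\begin{equation}\label{eq:p1}
  p_1>0.
\end{equation}

\subsection{Domains with nonnegative torsion coefficients}

We write $\|\cdot\|$ for the $\ell^1$ norm and set
\[
  U=\{u=(u_k)_{k\ge1}:\ u_k\ge0,\ \|u\|<1\}.
\]
For $u\in U$ and $|z|\le1$ define
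\[
  f_u(z)=\frac1m\sum_{k\ge1}\frac{u_k}k(1-z^{km}),
  \qquad \tau_u(z)=|z|^2-1+2\Re f_u(z).
\]
Then $\tau_u(0)<0$, $\tau_u\ge0$ on $\T$, $\tau_u(1)=0$, and
\begin{equation}\label{eq:radial}
  \frac{\partial_r\tau_u}{2r}
  =1-\sum_{k\ge1}u_kr^{km-2}\cos km\theta\ \ge\ 1-\|u\|>0.
\end{equation}
So the zero set of $\tau_u$ in $\overline\D$ is a polar graph
$r=R_u(\theta)$, with $R_u\in E$ and $R_u(0)=1$. By \eqref{eq:radial}
the map $u\mapsto R_u$ is continuous. It is also injective, because
$\tau_u$ is the torsion function of $D_{R_u}$.

\subsection{A fixed-point equation for the moments}

Let $\delta_k$ be the unit mass at $k\in\Z$, and let $*$ denote
convolution. For $u\in U$ and $q\in\ell^1(\Z)$ put
\begin{equation}\label{eq:T}
  T_u(q)=\Big(1-\frac2m\sum_{k\ge1}\frac{u_k}k\Big)\delta_0
  +\frac1m\sum_{k\ge1}\frac{u_k}k\big(\delta_k+\delta_{-k}*q^{*km}\big),
\end{equation}
whenever the series converges.

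\begin{lemma}\label{lem:P}
For $u\in U$ there is a unique probability vector $P(u)$ on $\Z$ with
$P(u)=T_u(P(u))$. Moreover
\begin{equation}\label{eq:lip}
  m\|P(u)-P(u')\|\le\frac4{1-\|u\|}\sum_{k\ge1}\frac{|u_k-u_k'|}k.
\end{equation}
\end{lemma}

\begin{proof}
The map $T_u$ preserves the closed set of probability vectors. On that
set $\|q^{*j}-\tilde q^{*j}\|\le j\|q-\tilde q\|$, so $T_u$ is a
contraction with constant $\|u\|$. Since
$\|T_u(q)-T_{u'}(q)\|\le\frac4m\sum|u_k-u_k'|/k$, we also get
\eqref{eq:lip}.
\end{proof}

For $n\ge1$ the fixed-point equation reads
\begin{equation}\label{eq:Pn}
  mP_n(u)=\frac{u_n}n+\sum_{k\ge1}\frac{u_k}k\big(P(u)^{*km}\big)_{n+k}.
\end{equation}

\begin{proposition}[Moments are probabilities]\label{prop:moments}
For all $u\in U$ and $n\in\Z$ we have $p_n(R_u)=P_n(u)$.
\end{proposition}

\begin{proof}
Both sides are continuous in $u$, so we may assume that $u$ has finite
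support. We claim that $p_n(R_{tu})$ and $P_n(tu)$ are real-analytic
in $t\in[0,1]$. For the first, apply the analytic implicit function
theorem to the polynomial $\tau_{tu}$, using \eqref{eq:radial}. For
the second, note that $T_{tu}(q)$ is a polynomial in
$(t,q)\in\R\times\ell^1(\Z)$. Its $q$-derivative at a probability
vector has norm at most $\|u\|<1$. The same theorem therefore applies
along the continuous curve $t\mapsto P(tu)$.

It now suffices to treat small $t>0$. For such $t$ and
$\frac12\le|z|\le2$, the contraction principle shows that
\[
  \zeta=1-tf_u(z)-tf_u(\zeta/z)
\]
has exactly one solution $\zeta(z)$ with $|\zeta-1|\le\frac12$, and
that this solution is holomorphic in $z$. On the curve $r=R_{tu}$ the
equation $\tau_{tu}=0$ says that $|z|^2$ is a solution. On $\T$,
taking generating functions in \eqref{eq:T} shows that
$\sum_nP_n(tu)z^{nm}$ is a solution. Both are uniformly close to $1$,
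so both equal $\zeta(z)$. By Cauchy's theorem,
\[
  P_n(tu)=\frac1{2\pi i}\int_\T\frac{\zeta(z)\,dz}{z^{nm+1}}
  =\frac1{2\pi i}\int_{r=R_{tu}}\bar z\,z^{-nm}\,dz=p_n(R_{tu}).
  \qedhere
\]
\end{proof}

In particular, for $R=R_u$ the series in \eqref{eq:inner} converges on
$\overline\D$, and \eqref{eq:inner} holds on the closure of $D_{R_u}$.
Using $\tau_u=0$ to eliminate $|z|^2$, we find for any $\Omega$ that
\begin{equation}\label{eq:residual}
  \psi_{R_u}-\tfrac12\Omega|z|^2
  =\frac1{2m^2}\sum_{n\ge1}\frac{cu_n-mP_n(u)}n\Re z^{nm}+\text{const}
  \quad\text{on }r=R_u.
\end{equation}

\subsection{Positive patches}

Call a patch on $\cm$ \emph{positive} if $p_n\ge0$ for all $n\ge1$.

\begin{lemma}\label{lem:positive}
Suppose that the patch at some $s>0$ is positive, and let
$u_n=mp_n/c$ for $n\ge1$. Then $u\in U$, $\|u\|=\beta\in(0,1)$,
$R=R_u$, and $4\Psi=\frac cm\tau_u$ on $\overline D$. Moreover
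$p=P(u)$, and $p_n>0$ for all $n\in\Z$.
\end{lemma}

\begin{proof}
By \eqref{eq:inner},
$\sum_{n\ge1}p_nz^{nm}=|z|^2-4z\partial_z\psi$ near $0$. The right
side is holomorphic in $D\supset[0,1)$, so by Pringsheim's theorem the
series converges in $\D$. Letting $z\uparrow1$ gives
\[
  \sum_{n\ge1}p_n=1-2\psi_r(1)=(1-2\Omega)\beta.
\]
Thus $\|u\|=\beta$. This number is positive by \eqref{eq:p1}, and it
is less than $1$ because $\Psi_r(1)>0$ and $\Omega<\frac12$. Now
\eqref{eq:inner} and $\Psi(1)=0$ give $4\Psi=\frac cm\tau_u$ on
$\overline D$. Hence $R=R_u$, and Proposition~\ref{prop:moments} gives
$p=P(u)$.

We have $p_1>0$, and \eqref{eq:T} shows that $p_0>0$ and
$mp_n\ge u_1(p^{*m})_{n+1}$ for all $n$. Since $m\ge3$, it follows that
\[
  mp_n\ge u_1p_{n-1}p_1^2p_0^{m-3},\qquad
  mp_n\ge u_1p_{n+1}p_0^{m-1}.
\]
Induction in both directions gives $p_n>0$ for all $n$.
\end{proof}

\section{Positivity along the global curve}\label{sec:pos}

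\subsection{A relaxed problem}

Fix $N\ge1$. For positive $R\in E$ with $R(0)=1$, $\Omega\in\R$ and
$e=(e_0,\dots,e_N)\in\R^{N+1}$, define $\V(R,\Omega,e)\in E$ by
\[
  \V(R,\Omega,e)(\theta)=\psi_R(z)-\tfrac12\Omega|z|^2
  -\sum_{n=0}^Ne_n\Re z^{nm},\qquad z=R(\theta)e^{i\theta}.
\]
Each patch on $\cm$ gives a zero $X(s)=(R,\Omega,(e_0,0,\dots,0))$ of
$\V$, which depends continuously on $s$.

\begin{lemma}[Fredholm property]\label{lem:fredholm}
The map $\V$ is $C^1$. For each $s\ge0$ its derivative at $X(s)$ is
Fredholm of index $N+1$, and is surjective if $N$ is large enough.
\end{lemma}

\begin{proof}
Consider the map $(R_1,R_2)\mapsto\psi_{R_1}(R_2(\theta)e^{i\theta})$.
It has a continuous derivative in $R_2$ by the continuity properties
of $\nabla\psi_R$. For $r,\varrho$ in a compact subset of
$(0,\infty)$, the kernel $r\log|\varrho e^{i\theta}-re^{i\varphi}|$ is
bounded by $C(1+|\log|e^{i\theta}-e^{i\varphi}||)$, and it is
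uniformly continuous away from $\theta=\varphi$. Hence the map also
has a continuous derivative in $R_1$, and this derivative is a norm
limit of operators with continuous kernels. So $\V$ is $C^1$. Its
$R$-derivative at $X(s)$ is the restriction to $\{h(0)=0\}$ of
\[
  Lh(\theta)=\Psi_r\big(R(\theta)e^{i\theta}\big)h(\theta)
  +\frac1{2\pi}\int_0^{2\pi}
  \log\big|R(\theta)e^{i\theta}-R(\varphi)e^{i\varphi}\big|\,
  R(\varphi)h(\varphi)\,d\varphi.
\]
The first term is invertible on $E$ because $\Psi_r>0$, and the second
is compact. Thus $L$ has index $0$. The constraint $h(0)=0$ lowers the
index by one, and the variables $(\Omega,e)$ raise it by $N+2$.

Harmonic polynomials are dense in the continuous functions on a Jordan
curve~\cite{Walsh}. Averaging over the symmetry group, we see that the
restrictions of $\Re z^{nm}$, $n\ge0$, to $\partial D$ span a dense
subspace of $E$. The range of the $R$-derivative is closed and has
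finite codimension, so together with finitely many of these functions
it spans $E$.
\end{proof}

We next construct zeros of $\V$ from nonnegative sequences. For the
disk at $s=0$ we set $u=0$.

\begin{lemma}[A family of nonnegative solutions]\label{lem:family}
Suppose that the patch at $s_0\ge0$ is positive, with associated
$u^0$ and $c_0$. Let $N$ be sufficiently large; if $s_0=0$, we may
take $N=1$. Put $v^0=(u^0_1,\dots,u^0_N)$. For
$(v,c)\in[0,\infty)^N\times\R$ near $(v^0,c_0)$ there is
$u=u(v,c)\in U$, continuous in $(v,c)$, with
\begin{equation}\label{eq:tail}
  (u_1,\dots,u_N)=v,\qquad cu_n=mP_n(u)\quad\text{for }n>N.
\end{equation}
It satisfies $u(v^0,c_0)=u^0$, and $u(0,c)=0$ if $s_0=0$. It defines a
continuous injective family $Y(v,c)=(R_u,\Omega,e)$ of zeros of $\V$,
with $Y(v^0,c_0)=X(s_0)$.
\end{lemma}

\begin{proof}
Write $u=(v,t)$ with $t=(u_n)_{n>N}$, and consider the map
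\[
  t\mapsto\big(mP_n(v,t)/c\big)_{n>N}.
\]
It preserves nonnegativity, and for $(v,c)=(v^0,c_0)$ it fixes the
tail $t^0$ of $u^0$. By \eqref{eq:lip}, its Lipschitz constant near
this point is at most $C/N$, with $C$ independent of $N$. So it is a
uniform contraction for large $N$.

If $s_0=0$ and $N=1$, we use \eqref{eq:Pn} instead. The mass of
$P(u)^{*km}$ outside $0$ is at most $km(1-P_0(u))\le2k\|u\|$. If
$u_1=u_1'$, this and \eqref{eq:lip} give
\[
  m\sum_{n\ge2}|P_n(u)-P_n(u')|
  \le\Big(\frac12+2\|u\|+\frac{2\|u'\|}{1-\|u\|}\Big)\|u-u'\|.
\]
So the map is a uniform contraction near $u=0$, $c=1$.

In both cases, for $(v,c)$ close to $(v^0,c_0)$, the map preserves the
set of nonnegative sequences in a small closed ball about $t^0$. Its
unique fixed point there is continuous in $(v,c)$ and solves
\eqref{eq:tail}. Since $P(0)=\delta_0$, uniqueness gives $u(0,c)=0$
when $s_0=0$.

By \eqref{eq:residual} and \eqref{eq:tail}, $\V(R_u,\Omega,e)=0$ with
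$e_n=(cu_n-mP_n(u))/2m^2n$ for $1\le n\le N$ and a suitable $e_0$.
Evaluating at $\theta=0$ shows that $e_0$ is continuous too. Finally,
$\Omega$ determines $c$ and $R_u$ determines $u$, so $Y$ is injective.
\end{proof}

\subsection{Small solutions}

\begin{lemma}\label{lem:small}
The patches on $\cm$ are positive for all sufficiently small $s>0$.
\end{lemma}

\begin{proof}
Take $s_0=0$ and $N=1$. By Lemma~\ref{lem:fredholm}, the derivative of
\begin{equation}\label{eq:chart}
  (R,\Omega,e)\mapsto\big(\V(R,\Omega,e),\,\Omega,\,p_1(R)\big)
\end{equation}
at $X(0)$ has index $0$. At the disk, $L$ preserves constants and
\[
  L\cos nm\theta=\frac1{2m}\Big(1-\frac1n\Big)\cos nm\theta,
  \qquad n\ge1.
\]
Suppose that $(h,\dot\Omega,\dot e)$ lies in the kernel. Then
$\dot\Omega=0$, and the formula for $L$ shows that $h$ has no modes
with $n\ge2$. The derivative of $p_1$ is
$\frac1\pi\int h\cos m\theta\,d\theta$, so the mode $n=1$ is absent as
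well. As $h(0)=0$, we get $h=0$ and then $\dot e=0$. By the inverse
function theorem, \eqref{eq:chart} is injective on a neighborhood
$\mathcal O$ of $X(0)$.

Choose $\varepsilon>0$ so that $Y(v,c)\in\mathcal O$ for
$0\le v\le\varepsilon$ and $|c-1|\le\varepsilon$. For each such $c$,
the continuous function $v\mapsto P_1(u(v,c))$ vanishes at $v=0$. By
\eqref{eq:Pn} it is at least $\varepsilon/m$ at $v=\varepsilon$.

For small $s>0$ we have $X(s)\in\mathcal O$,
$|c(s)-1|\le\varepsilon$ and, by \eqref{eq:p1},
$0<p_1(s)<\varepsilon/m$. So there is $v$ with
$P_1(u(v,c(s)))=p_1(s)$. By Proposition~\ref{prop:moments}, the points
$X(s)$ and $Y(v,c(s))$ have the same image under \eqref{eq:chart}, so
they coincide. Hence $p(s)=P(u(v,c(s)))\ge0$.
\end{proof}

\subsection{Continuation}

\begin{proposition}[Persistence of positivity]\label{prop:global}
Every patch on $\cm$ is positive.
\end{proposition}

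\begin{proof}
The set of $s>0$ at which the patch is positive is closed in
$(0,\infty)$, because each $p_n$ is continuous. It is nonempty by
Lemma~\ref{lem:small}. To see that it is open, let $s_0$ belong to it,
and take $N$ large enough for Lemmas~\ref{lem:fredholm} and
\ref{lem:family}.

Near $X(s_0)$, the zero set of $\V$ is a manifold of dimension $N+1$.
By Lemma~\ref{lem:positive} all entries of $v^0$ are strictly
positive. Thus $Y$ is a continuous injection of a full neighborhood of
$(v^0,c_0)$ in $\R^{N+1}$ into this manifold. By invariance of domain,
its image contains every zero of $\V$ close to $X(s_0)$. In
particular, for $s$ near $s_0$ we have $R(s)=R_u$ for some $u\in U$.
Proposition~\ref{prop:moments} then gives $p(s)=P(u)\ge0$.
\end{proof}

\section{Uniform bounds}\label{sec:bounds}

The conclusions of Lemma~\ref{lem:positive} now hold for all $s>0$,
and we use them freely.

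\subsection{The angular velocity}

Let $\xi_1,\xi_2,\dots$ be independent random variables with law $p$,
and put
\[
  \Sigma_j=\xi_1+\dots+\xi_j,\qquad
  \rho_k=\Prob(\Sigma_{km}>k),\qquad x_k=u_k/\beta.
\]
Thus $x_k=\Prob(\xi_1=k\mid\xi_1>0)$. Equation \eqref{eq:Pn} becomes
\begin{equation}\label{eq:system}
  \Big(c-\frac1n\Big)u_n
  =\sum_{k\ge1}\frac{u_k}k\,\Prob(\Sigma_{km}=n+k),\qquad n\ge1.
\end{equation}
Keeping only the term $k=1$ in the equation for $n=1$ gives
\begin{equation}\label{eq:first}
  c-1\ge\Prob(\Sigma_m=2)
  \ge\binom m2p_1^2p_0^{m-2}+mp_2p_0^{m-1}>0.
\end{equation}
This already proves $\Omega<\Omega_m$. Summing \eqref{eq:system} over
$n$ gives
\begin{equation}\label{eq:sum}
  c=\sum_{k\ge1}\frac{x_k}k(1+\rho_k).
\end{equation}

\begin{lemma}[A binomial estimate]\label{lem:binomial}
Let $m\ge3$ and $0<\mu\le\frac32$. If $B$ is binomial with parameters
$m$ and $\mu/m$, then
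\[
  \Prob(B\ge2)\le\frac{\mu^2}{2(1+\mu/3)^2}.
\]
\end{lemma}

\begin{proof}
Put $y=\mu/3\le\frac12$. For $m=3$ and $m=4$, the ratio of the left
side to the right side is, respectively,
\[
  \tfrac23\big(1-\tfrac23y\big)(1+y)^2,\qquad
  \tfrac34\big(1-y+\tfrac9{32}y^2\big)(1+y)^2.
\]
The derivatives have the signs of $\frac43-2y$ and
$1-\frac{39}{16}y+\frac98y^2$, which are positive on $[0,\frac12]$. At
$y=\frac12$ the ratios are $1$ and $\frac{1971}{2048}$.

For $m\ge5$ we compare derivatives in $\mu$, since both sides vanish
at $\mu=0$. The ratio of the derivatives is
$(1-\frac1m)(1-\frac\mu m)^{m-2}(1+\frac\mu3)^3$. This function is
log-concave and is largest at $\mu=6/(m+1)$, where it equals
\[
  M_m=\Big(1-\frac1m\Big)\Big(1-\frac6{m(m+1)}\Big)^{m-2}
  \Big(1+\frac2{m+1}\Big)^3.
\]
From $\log(1+t)\le t$ we get $\log M_m\le\frac{11-m}{m(m+1)}$, so
$M_m\le1$ for $m\ge11$. To three decimals, $M_5,\dots,M_{10}$ are
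$0.971$, $0.956$, $0.950$, $0.948$, $0.948$, $0.948$.
\end{proof}

\begin{proposition}[Two parabolas]\label{prop:c}
For all $s>0$ we have $\beta^2/128<c-1<\beta^2/2$. As $s\to0$,
$(c-1)/\beta^2\to(m-1)/2m$.
\end{proposition}

\begin{proof}
We begin with the upper bound. If $\Sigma_{km}>k$, then one of $k$
consecutive blocks of $m$ variables has sum greater than $1$. Hence
$\rho_k\le k\rho_1$, and \eqref{eq:sum} gives
\begin{equation}\label{eq:crho}
  c\le\frac{1+x_1}2+\rho_1.
\end{equation}
Let $B$ be the number of positive variables among $\xi_1,\dots,\xi_m$.
It is binomial with parameters $m$ and $\mu/m$, where $\mu=c\beta$. If
$\Sigma_m\ge2$, then either $B\ge2$, or $B=1$ and the positive
variable is at least $2$. So
\[
  \rho_1\le\Prob(B\ge2)+(1-x_1)\Prob(B=1).
\]
Since $\Prob(B=1)\le(1-\frac1m)^{m-1}\le\frac12$, we conclude that
\begin{equation}\label{eq:cB}
  c-1\le\Prob(B\ge2).
\end{equation}

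Suppose that $c\le\frac32$, so that $0<\mu<\frac32$. By
Lemma~\ref{lem:binomial},
\[
  c-1\le\frac{\mu^2}{2(1+\mu/3)^2}<\frac\mu3,
\]
where the last inequality is equivalent to $(\mu-\frac32)(\mu-6)>0$.
Thus $1+\mu/3>c$. Inserting this in the first inequality gives
$c-1<\mu^2/2c^2=\beta^2/2<\frac12$. In particular $c$ never equals
$\frac32$. As $c$ is continuous and $c(0)=1$, the assumption
$c\le\frac32$ holds on all of $\cm$, and the upper bound is proved.

For the lower bound, use $c>1$ and $\rho_k\le1$ in \eqref{eq:sum}.
This gives $1<2x_1+x_2+\frac23(1-x_1-x_2)$, that is,
\begin{equation}\label{eq:x12}
  4x_1+x_2>1.
\end{equation}
Let $\ell=(1-\frac2m)^{(1+x_1)/2}$. By \eqref{eq:T} and Bernoulli's
inequality, both $p_0$ and $\frac{m-1}m$ are at least
$1-\frac{1+x_1}m\ge\ell$. Also $(1-\frac2m)^{m-1}\ge\frac19$. Indeed,
equality holds for $m=3$, and the logarithm of the left side is
$-2y^{-1}\operatorname{artanh}y$ with $y=1/(m-1)$, which increases
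with $m$. So $\ell^{m-1}\ge3^{-1-x_1}$. Since $mp_k>\beta x_k$,
\eqref{eq:first} yields
\[
  c-1>\beta^2\,3^{-1-x_1}\big(\tfrac12x_1^2+x_2\big).
\]
The coefficient of $\beta^2$ is at least $3^{-5/4}/32>1/128$. For
$x_1\ge\frac14$ this holds because $x^23^{-x}$ increases on $[0,1]$.
For $x_1\le\frac14$ it holds because \eqref{eq:x12} gives
$\frac12x_1^2+x_2>\frac12x_1^2+1-4x_1\ge\frac1{32}$.

Finally let $s\to0$. Then $c\to1$, $\beta\to0$, $p_0\to1$ and
$\rho_1\to0$, so $x_1\to1$ by \eqref{eq:crho}. By \eqref{eq:first} and
\eqref{eq:cB},
\[
  \binom m2\Big(\frac{c\beta x_1}m\Big)^2p_0^{m-2}
  \le c-1\le\binom m2\Big(\frac{c\beta}m\Big)^2,
\]
which gives the stated limit.
\end{proof}

\subsection{The shape and the interior flow}

\begin{proposition}\label{prop:shape}
Theorem~\ref{thm:main}\ref{it:shape} holds.
\end{proposition}

\begin{proof}
Let $a=R(\pi/m)=\min R$. The equation $\tau_u(ae^{i\pi/m})=0$ gives
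\[
  \frac m2(1-a^2)=\sum_{k\ge1}\frac{u_k}k\big(1-(-a^m)^k\big)<1+a^m.
\]
Suppose that $a^m\le\frac18$. The right side is then at most
$\frac98$. The left side is at least $(1-8^{-t})/t$ with
$t=\frac2m\le\frac23$. This function of $t$ is decreasing and equals
$\frac98$ at $t=\frac23$, which is a contradiction. So
$a>8^{-1/m}\ge\frac12$.

By \eqref{eq:radial},
\[
  \frac{\Psi_r}r=\frac c{2m}\Big(1-\sum_{k\ge1}u_kr^{km-2}\cos km\theta\Big)
  \ge\frac c{2m}(1-\beta)>0\quad\text{on }\overline D\setminus\{0\}.
\]
Since $u_1>0$ and $m\ge3$, equality holds only at the crests. It
follows that $\Psi_r\ge(1-\beta)/4m$ on $\partial D$. Undoing the
dilation multiplies $\Psi_r$ by $\max_\T|\phi|$, which is at least $1$
by the maximum principle for $\phi(w)/w$. Theorem~\ref{thm:HMW} now
forces $\beta\to1$.
\end{proof}

\section{Singularities and the conformal map}\label{sec:sing}

\subsection{The Schwarz function}

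Fix $s>0$. Put $S_+=\bar z-4\partial_z\psi$ in $D$ and
$S_-=4\partial_z\psi$ outside $D$. These functions are holomorphic, and
\begin{equation}\label{eq:split}
  \bar z=S_+(z)+S_-(z)\quad\text{on }\partial D.
\end{equation}
Since $\partial D$ is analytic, it has a Schwarz function $S$. By
\eqref{eq:split} and Morera's theorem, $S_\pm$ continue across
$\partial D$ as $S-S_\mp$. By \eqref{eq:inner}, \eqref{eq:outer} and
Pringsheim's theorem, the series
\[
  S_+(z)=\sum_{n\ge1}p_nz^{nm-1},\qquad S_-(z)=\sum_{n\le0}p_nz^{nm-1}
\]
have radii of convergence $r_+>1$ and $r_-<1$. We use $S$ also for
their sum on $r_-<|z|<r_+$. It is strictly convex on $(r_-,r_+)$,
because the exponents are at least $2$ or negative.

The curve $\partial D$ is symmetric about the real axis and has a
vertical tangent at $1$. Hence $S(1)=1$, $S'(1)=-1$, and $S(S(z))=z$
near $1$. Let $F$ be the primitive of $S_+$ with $F(1)=0$. Then
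$4\Psi=(1-2\Omega)(|z|^2-1)-2\Re F$ in $D$, so near $z=1$
\begin{equation}\label{eq:functional}
  (1-2\Omega)\big(zS(z)-1\big)=F(z)+F(S(z)).
\end{equation}
Differentiating, we obtain
\begin{equation}\label{eq:ode}
  \big((1-2\Omega)z-S_+(S)\big)S'=2\Omega S-S_-(z).
\end{equation}

\begin{lemma}[A critical point]\label{lem:critical}
There is $r_*\in(1,r_+)$ with $S'<0$ on $[1,r_*)$ and $S'(r_*)=0$. The
number $z_*=S(r_*)$ satisfies
\[
  S_+(r_*)=(1-2\Omega)z_*,\qquad\beta<z_*<1.
\]
For each $s_1>0$ there is $\delta>0$ such that
$p_k\le(1+\delta)^{1-km}$ for all $k\ge1$ and $0<s\le s_1$.
\end{lemma}

\begin{proof}
Let $[1,r_*)$ be the largest subinterval of $[1,r_+)$ on which $S'<0$.
There $p_1r^{m-1}\le S(r)\le1$. So $r_*$ is finite, and $S$ has a limit
$z_*\in(0,1)$ at $r_*$. Equation \eqref{eq:ode} holds on $[1,r_*)$ by
analytic continuation, and
\[
  (1-2\Omega)r_*-S_+(z_*)\ge(1-2\Omega)-S_+(1)=(1-2\Omega)(1-\beta)>0.
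\]
Thus $(r_*,z_*)$ is a regular point of the analytic differential
equation \eqref{eq:ode}. It follows that $S$, and hence $S_+=S-S_-$,
continues analytically across $r_*$. By Pringsheim's theorem
$r_*<r_+$, and so $S'(r_*)=0$.

Now \eqref{eq:ode} gives $S_-(r_*)=2\Omega z_*$, and therefore
$S_+(r_*)=(1-2\Omega)z_*$. Since $S_+(r_*)>S_+(1)$, we get
$z_*>\beta$. Moreover
\[
  S_-(1)-S_-(r_*)=1-(1-2\Omega)\beta-2\Omega z_*>(1-2\Omega)(1-\beta).
\]
The right side has a positive lower bound for $s\le s_1$. The function
$S_-=4\partial_z\psi$ has a modulus of continuity on $[1,\infty)$ which
does not depend on $s$. Hence $r_*\ge1+\delta$ for some $\delta>0$.
The last claim follows from $p_kr_*^{km-1}\le S(r_*)<1$.
\end{proof}

\begin{proposition}\label{prop:sing}
Theorem~\ref{thm:main}\ref{it:sing} holds.
\end{proposition}

\begin{proof}
Because $S\circ S$ is the identity near $1$, the inverse of
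$S|_{[1,r_*)}$ continues $S$ analytically along $(z_*,1]$. Since
$S'(r_*)=0$ and $S''(r_*)>0$, this inverse has a convergent expansion
\[
  S(z)=r_*-C_1(z-z_*)^{1/2}+\cdots,\qquad C_1>0,
\]
in powers of $(z-z_*)^{1/2}$. By Pringsheim's theorem $r_-=z_*$. By
monotone convergence, the Laurent series converges absolutely on
$|z|=z_*$ and $S(z_*)=r_*$.

On the annulus $z_*\le|z|\le1$ we have $|S(z)|\le S(|z|)\le r_*<r_+$,
so \eqref{eq:functional} holds there. Suppose that $|z|=z_*$ and
$z^m\ne z_*^m$. Then $|S(z)|<r_*$, because $p_0$ and $p_1$ are
positive. Hence
\[
  |S_+(S(z))|<S_+(r_*)=(1-2\Omega)|z|.
\]
The implicit function theorem, applied to \eqref{eq:functional}, shows
that $S$ is analytic at $z$. Since $S_+$ is holomorphic in $\D$, the
singularities of $S_-$ on $|z|=z_*$ are as claimed.

The series $\sum_{n\ge0}p_{-n}y^n$ therefore has a single singularity
on its circle of convergence, a square root at $y=z_*^{-m}$. The
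transfer theorem of singularity analysis~\cite[Section VI.3]{FS} then
gives $p_{-n}\sim C_2n^{-3/2}z_*^{nm}$ with $C_2>0$. Recall that
$\pi p_{-n}=\int_Dz^{nm}\,dA$.
\end{proof}

\subsection{Coefficients of the conformal map}

\begin{proposition}\label{prop:conformal}
For $s>0$ we have $a_n>0$ for all $n\ge1$.
\end{proposition}

\begin{proof}
The conformal map of the dilated patch is
$\Phi=\phi/\phi(1)=\sum_{n\ge0}\alpha_nw^{1-nm}$, where $\alpha_0>0$
and $\alpha_n=\alpha_0a_n$. Write $[w^j]$ for the $j$th Fourier
coefficient on $\T$, and $\|\cdot\|$ for the $\ell^1$ norm of the
coefficients. By Theorem~\ref{thm:HMW}, $\Phi$ is continuous in $s$ in
this norm. The function $S_-\circ\Phi$ contains only negative powers of
$w$, so \eqref{eq:split} gives
\begin{equation}\label{eq:alpha}
  \alpha_n=\sum_{k\ge1}p_k\,[w^{nm-1}]\Phi^{km-1},\qquad n\ge1.
\end{equation}

Let $G$ be the set of $s\ge0$ at which all $\alpha_n\ge0$. It is closed
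and contains $0$. For $s\in G$ we have $\|\Phi\|=\Phi(1)=1$. If also
$s>0$, then \eqref{eq:alpha} gives $\alpha_n\ge p_n\alpha_0^{nm-1}>0$.
So it suffices to show that $G$ is open.

Let $s\notin G$, and let $N(s)$ be the first index with $\alpha_n<0$.
Split $\Phi=\Phi^+-\Phi^-$ according to the signs of the coefficients.
Then
\[
  (\Phi^+)^{km-1}-\Phi^{km-1}
  =\Phi^-\sum_{j=0}^{km-2}\Phi^j(\Phi^+)^{km-2-j}.
\]
The right side has norm at most $km\|\Phi\|^{km}\|\Phi^-\|$. Its degree
is at most $(k-N(s))m-1$, so it has no positive powers of $w$ unless
$k>N(s)$. The coefficients of $(\Phi^+)^{km-1}$ are nonnegative. We sum
\eqref{eq:alpha} over those $n$ with $\alpha_n<0$, and divide by
$\|\Phi^-\|$, to get
\begin{equation}\label{eq:contra}
  1\le\sum_{k>N(s)}km\,p_k\|\Phi\|^{km}.
\end{equation}

Suppose now that $s_j\notin G$ and $s_j\to s_0\in G$. Then
$\|\Phi(s_j)\|\to1$. By Lemma~\ref{lem:critical}, for large $j$ the
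terms in \eqref{eq:contra} are dominated by a fixed summable sequence.
If $s_0>0$, then $N(s_j)\to\infty$, because all $\alpha_n(s_0)$ are
positive. If $s_0=0$, then $p_k(s_j)\to0$ for each $k\ge1$. In both
cases the sum in \eqref{eq:contra} tends to $0$, a contradiction.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main} and
Corollary~\ref{cor:range}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:global} and Lemma~\ref{lem:positive} show that
$p$ is a strictly positive probability vector and that $0<\beta<1$.
Together with Proposition~\ref{prop:conformal}, this proves
\ref{it:pos}. Part \ref{it:omega} is Proposition~\ref{prop:c}, since
$\Omega_m-\Omega=(c-1)/2m$. Parts \ref{it:shape} and \ref{it:sing} are
Propositions~\ref{prop:shape} and \ref{prop:sing}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:range}]
The function $\Omega(s)$ is continuous and starts at $\Omega_m$. Since
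$\beta\to1$, \eqref{eq:parabolas} gives
$\limsup_{s\to\infty}\Omega\le\Omega_m-\frac1{256m}$. This proves the
first claim.

Given $\Omega\in(\frac{127}{256},\frac12)$, put
$\nu=1/(1-2\Omega)>128$. By the first claim, $\Omega$ occurs on the
$m$-fold curve whenever $\nu<m<\frac{129}{128}\nu$. This interval has
length $\nu/128>1$, so it contains at least one integer and at least
$\nu/128-1$ of them. Patches obtained from different $m$ are not
similar, because they have different numbers of crests.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Burbea} J.~Burbea, Motions of vortex patches,
\emph{Lett. Math. Phys.} 6 (1982), 1--16.

\bibitem{CCG} A.~Castro, D.~C\'ordoba and J.~G\'omez-Serrano,
Uniformly rotating analytic global patch solutions for active scalars,
\emph{Ann. PDE} 2 (2016), Art.~1.

\bibitem{Davis} P.~J.~Davis, \emph{The Schwarz Function and its
Applications}, Mathematical Association of America, 1974.

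\bibitem{DZ} G.~S.~Deem and N.~J.~Zabusky, Vortex waves: stationary
``V states,'' interactions, recurrence, and breaking,
\emph{Phys. Rev. Lett.} 40 (1978), 859--862.

\bibitem{FS} P.~Flajolet and R.~Sedgewick, \emph{Analytic
Combinatorics}, Cambridge University Press, 2009.

\bibitem{Fraenkel} L.~E.~Fraenkel, \emph{An Introduction to Maximum
Principles and Symmetry in Elliptic Problems}, Cambridge University
Press, 2000.

\bibitem{GPSY} J.~G\'omez-Serrano, J.~Park, J.~Shi and Y.~Yao,
Symmetry in stationary and uniformly rotating solutions of active
scalar equations, \emph{Duke Math. J.} 170 (2021), 2957--3038.

\bibitem{Grant} M.~A.~Grant, The singularity at the crest of a finite
amplitude progressive Stokes wave, \emph{J. Fluid Mech.} 59 (1973),
257--262.

\bibitem{HMW} Z.~Hassainia, N.~Masmoudi and M.~H.~Wheeler, Global
bifurcation of rotating vortex patches, \emph{Comm. Pure Appl. Math.}
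73 (2020), 1933--1980; arXiv:1712.03085.

\bibitem{Hmidi} T.~Hmidi, On the trivial solutions for the rotating
patch model, \emph{J. Evol. Equ.} 15 (2015), 801--816.

\bibitem{HMV1} T.~Hmidi, J.~Mateu and J.~Verdera, Boundary regularity
of rotating vortex patches, \emph{Arch. Ration. Mech. Anal.} 209
(2013), 171--208.

\bibitem{HMV2} T.~Hmidi, J.~Mateu and J.~Verdera, On rotating doubly
connected vortices, \emph{J. Differential Equations} 258 (2015),
1395--1429.

\bibitem{HTZ} D.~Huang, J.~Tong and X.~Zheng, Uniformly rotating
vortex patches with 90-degree corners, arXiv:2608.13134 (2026).

\bibitem{NZ} S.~Natanzon and A.~Zabrodin, Symmetric solutions to
dispersionless 2D Toda hierarchy, Hurwitz numbers, and conformal
dynamics, \emph{Int. Math. Res. Not.} (2015), 2082--2110.

\bibitem{Park} J.~Park, Quantitative estimates for uniformly-rotating
vortex patches, \emph{Adv. Math.} 411 (2022), 108779;
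arXiv:2010.06754.

\bibitem{PT} P.~I.~Plotnikov and J.~F.~Toland, The Fourier
coefficients of Stokes' waves, in \emph{Nonlinear Problems in
Mathematical Physics and Related Topics I}, Kluwer/Plenum, 2002.

\bibitem{Walsh} J.~L.~Walsh, The approximation of harmonic functions
by harmonic polynomials and by harmonic rational functions,
\emph{Bull. Amer. Math. Soc.} 35 (1929), 499--544.

\bibitem{WZZ} Y.~Wang, G.~Zhang and M.~Zhou, Boundary regularity of
uniformly rotating vortex patches and an unstable elliptic free
boundary problem, \emph{Ann. Inst. H. Poincar\'e C} 43 (2026),
759--785.

\bibitem{WOZ} H.~M.~Wu, E.~A.~Overman II and N.~J.~Zabusky,
Steady-state solutions of the Euler equations in two dimensions:
rotating and translating V-states with limiting cases.~I,
\emph{J. Comput. Phys.} 53 (1984), 42--71.

\end{thebibliography}
\end{document}
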